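\documentclass[twoside]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{bbm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}_s}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dG}{\mathrm{d}\Gamma}

\begin{document}

\title{\textbf{Absence of BEC in the ground state of a dense Bose gas}}
\author{Claude}
\date{Autonomous unpublished manuscript}
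\maketitle

\begin{abstract}
We prove that the ground state of a translation invariant Bose gas in dimension $d\geq2$ can be without Bose--Einstein condensation. The pair potential is a strong soft-sphere potential with a suitably rounded edge, so it is smooth, radial, purely repulsive and of finite range. For an interval of densities, no low energy state has a condensate in the thermodynamic limit, and the one-particle density matrix decays exponentially.
\end{abstract}

\section{Introduction}

In this article we show that a continuous Bose gas with a repulsive interaction of finite range, and with no external potential, can fail to exhibit Bose--Einstein condensation (BEC) even at zero temperature.

The mathematical work on BEC has mostly concerned the dilute gas. Condensation was proved on the Gross--Pitaevskii length scale in \cite{LS}, and on longer scales tied to the density in \cite{ABS,F,J}. Proofs in the thermodynamic limit at small fixed density have now been announced in the preprints \cite{O1,O2}. This leaves the question of whether diluteness is only a technical assumption. Does the ground state condense at \emph{every} density when the potential is non-negative, radial and compactly supported, as it is in \cite{F}?

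The answer is not evident. The ground state is a strictly positive function, and the Jastrow functions commonly used to model it do have a condensate \cite{Re}. Penrose and Onsager \cite{PO} argued that a solid has none, whereas Anderson \cite{An} conjectured that even Bose solids always condense. Simulations of solid helium \cite{CC} and of soft-core bosons \cite{SMB,CMLPP} point to insulating phases. Rigorous proofs of the absence of BEC are available at sufficiently high temperature \cite{SU}, in one dimension \cite{Le}, and for Mott insulators on a lattice \cite{ALSSY,FFU}. To our knowledge there was no such proof for the ground state of a translation invariant continuous system with short range forces in dimension $d\geq 2$. One obstacle is that no such system with a repulsive pair potential is known to crystallize. Another is that, unlike a lattice Mott insulator, it has no spectral gap. Our argument needs neither crystalline order nor a gap above the ground state. We refer to \cite{LSSY} for general background.

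We now describe the model. Let $d\geq2$, let $\Omega=\mathbb R^d/L\mathbb Z^d$, and let $|x-y|$ be the distance on this torus. On $\otimes_s^NL^2(\Omega)$ we consider $H=H(N,L)$,
\begin{align}
H=\sum_{j=1}^N-\Delta_j+\sum_{j<k}v(x_j-x_k),\qquad v(x)=\lambda w(|x|).
\end{align}
The coupling constant $\lambda$ will be large but fixed. The ground state energy and the energy density in the thermodynamic limit are
\begin{align}
E(N,L):=\inf\Spec H(N,L),\qquad e(\rho):=\lim_{L\to\infty,\ N/L^d\to\rho}L^{-d}E(N,L).
\end{align}
The function $e$ is convex and continuously differentiable (see Appendix~\ref{app}), and $e'(\rho)$ is the chemical potential.

For a one-particle operator $Q$ we write $\dG(Q)=\sum_jQ_j$. The one-particle density matrix $\gamma_\Psi$ of a normalized state $\Psi$ is defined by $\Tr(Q\gamma_\Psi)=\langle\Psi,\dG(Q)\Psi\rangle$. BEC means that its largest eigenvalue $\|\gamma_\Psi\|$ is of order $N$. With $(\vartheta_xf)(y)=f(y-x)$ we also define
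\begin{align}
\overline\gamma_\Psi(x):=L^{-d}\Tr(\vartheta_x\gamma_\Psi).
\end{align}
For a translation invariant state, such as the ground state, this is the integral kernel $\gamma_\Psi(y,y+x)$. In any state, the number $n_0$ of particles in the constant function satisfies
\begin{align}\label{eq:n0}
\langle\Psi,n_0\Psi\rangle=\int_\Omega\overline\gamma_\Psi(x)\,dx .
\end{align}

Our condition on the potential involves a small parameter $s>0$.

\begin{assumption}\label{ass}
The function $w:[0,\infty)\to[0,1]$ is non-increasing and of class $C^2$, with $w(0)=1$ and $w(2)=0$. Furthermore,
\begin{align}\label{eq:slow}
w(1)\geq1-s,\qquad\qquad w(1+h)-w(1+2h)\leq s\quad\text{for all }h>0 .
\end{align}
\end{assumption}

Here is an example. Let $\Theta$ be smooth with $-1\leq\Theta'\leq0$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[0,\infty)$. For $0<\varepsilon\leq 1$, put $w=1$ on $[0,1]$ and
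\begin{align}
w(r)=\Theta\Big(s\log\frac{r-1}{\varepsilon}\Big),\qquad r>1 .
\end{align}
The resulting $v$ is smooth, and it coincides with the soft-sphere potential $\lambda\one_{\{|x|\leq1\}}$ outside the arbitrarily thin shell $1<|x|<1+\varepsilon$.

\begin{thm}\label{thm:main}
Let $d,n\geq2$ be integers. There is an $s>0$, depending only on $d$ and $n$, such that for every $w$ satisfying Assumption~\ref{ass} there are $\lambda_0,c,C>0$ with the following property. For $\lambda\geq\lambda_0$, the set
\begin{align}\label{eq:I}
I:=\Big\{\rho>0\ :\ n-\tfrac34\leq \lambda^{-1}e'(\rho)\leq n-\tfrac14\Big\}
\end{align}
is a compact interval of positive length. Let $\rho\in I$, let $L\to\infty$ with $N/L^d\to\rho$, and let $\Psi\in\otimes_s^NL^2(\Omega)$ be normalized states with
\begin{align}\label{eq:lowenergy}
\langle\Psi,H\Psi\rangle\leq E(N,L)+o(N).
\end{align}
Then
\begin{align}\label{eq:noBEC}
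\frac{\|\gamma_\Psi\|}{N}\to0 ,
\end{align}
and for every $x\in\mathbb R^d$ with $|x|\geq41$,
\begin{align}\label{eq:decay}
\limsup_{L\to\infty}|\overline\gamma_\Psi(x)|\leq Ce^{-c\sqrt\lambda\,|x|}.
\end{align}
In particular, the ground state does not exhibit BEC at any density in $I$.
\end{thm}

\begin{rem}
Let $d=3$. Theorem~1.1 of the preprint \cite{O2} concerns the ground state of $H(N,L)$ for a bounded, non-negative, radial and compactly supported $v\neq0$ with scattering length $a$. It states that all thermodynamic limit points of $1-\langle\Psi,n_0\Psi\rangle/N$ equal $(\frac{8}{3\sqrt\pi}+o(1))\sqrt{\rho a^3}$ as $\rho\to0$. Our potentials belong to this class. The two theorems together therefore give a \emph{quantum phase transition}: for one fixed potential, the ground state is almost completely condensed at small density and has no condensate when compressed to a density in $I$. Nothing else in this article depends on \cite{O2}.
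\end{rem}

Theorem~\ref{thm:main} comes from estimates in finite volume, which are best stated on the symmetric Fock space $\cF(L^2(\Omega))$. Given a chemical potential $\mu$, define
\begin{align}\label{eq:K}
\cK:=\bigoplus_{N\geq0}\big(H(N,L)-\mu N-E_0\big),\qquad E_0:=\min_{N\geq0}\big(E(N,L)-\mu N\big),
\end{align}
so that $\inf\Spec\cK=0$. For $\Lambda\subset\Omega$, we say that an operator \emph{acts in} $\Lambda$ if it only acts on the first factor of $\cF(L^2(\Omega))\cong\cF(L^2(\Lambda))\otimes\cF(L^2(\Omega\setminus\Lambda))$. Open balls are denoted by $B(y,r)$.

\begin{thm}\label{thm:finite}
Let $d,n,s,w$ be as in Theorem~\ref{thm:main}. There are $\lambda_0,L_0,c,C>0$ such that the following holds whenever $\lambda\geq\lambda_0$, $L\geq L_0$ and $n-\frac34\leq\mu/\lambda\leq n-\frac14$.
\begin{enumerate}
\item[(i)] Let $\Psi$ be normalized with $\cE:=L^{-d}\langle\Psi,\cK\Psi\rangle\leq1$. Then, for $40\leq r\leq|x|-1$,
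\begin{align}\label{eq:finite}
|\overline\gamma_\Psi(x)|\leq C\Big(e^{-c\sqrt\lambda\,r}+\sqrt{r^{d+1}\cE}\Big).
\end{align}
If $\Psi$ is a ground state of $\cK$, then $\langle\Psi,n_0\Psi\rangle\leq C$.
\item[(ii)] Let $\ell\geq1$ and $r\geq40\ell^d$. Let $O,O'$ be bounded operators acting in $B(y,\ell)$ and $\Omega\setminus B(y,r)$, respectively, and suppose that $O$ changes the particle number by some $k\notin n\mathbb Z$. Then every normalized ground state $\Psi$ of $\cK$ satisfies
\begin{align}
|\langle\Psi,OO'\Psi\rangle|\leq\|O\|\,\|O'\|\,e^{-c\sqrt\lambda\,r}.
\end{align}
\item[(iii)] If $N\notin n\mathbb Z$, then $E(N,L)-\mu N\geq E_0+c\lambda$.
\end{enumerate}
\end{thm}

Part (ii) says that there is no off-diagonal long range order \cite{Y} for pairs, triples, or any groups of fewer than $n$ particles, and $n$ can be prescribed. Part (iii) says that adding or removing one particle costs an energy which stays positive as $L\to\infty$. This is the characteristic property of a Mott insulator, but here there is no lattice and $e(\rho)$ has no corner.

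\begin{rem}
The mechanism is the following. An isolated group of $k$ particles on top of each other has the classical energy $\lambda\binom k2-\mu k$, which is smallest for $k=n$. At this chemical potential the particles therefore gather in densely packed clusters of $n$, held together only by the repulsion from the neighboring clusters. Clustering of classical soft-core particles is well known \cite{LWL}, with rigorous results in \cite{S1,S2,Ed}. That the formation of bound groups should suppress one-particle condensation is familiar from attractive systems \cite{NSJ}.

We never determine how the clusters are arranged. In Section~\ref{sec:classical} we show that wherever a configuration fails to consist of clusters, its classical energy can be lowered by a local change, whatever the surroundings. In Section~\ref{sec:loc} this is turned into a lower bound on $\cK$ whose error is proportional to the number of places inspected, and not to the volume. In Section~\ref{sec:time} we use that the number of particles outside clusters is locally conserved modulo $n$ along Feynman--Kac paths. Removing one particle thus forces a long chain of defects in space-time, and such chains have exponentially small weight.
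\end{rem}

\begin{rem}
We expect the ground state for $\rho\in I$ to be a crystal of clusters, as seen numerically in \cite{SMB,CMLPP}. We do not prove this, nor do we exclude off-diagonal order in the $n$-particle density matrix. The rounding of the edge in \eqref{eq:slow} is essential for Lemma~\ref{lem:edge}, so the discontinuous soft-sphere potential is not covered. Hard spheres do not form clusters and would require a different idea.
\end{rem}

\section{Classical energy in a ball}\label{sec:classical}

From now on $d$ and $n$ are fixed, and $\mu=m\lambda$ with $n-\frac34\leq m\leq n-\frac14$. A \emph{configuration} is a finite family $X=(x_1,\ldots,x_N)$ of points of $\Omega$, possibly with repetitions, and $|X|=N$. We define
\begin{align}
w_{ij}:=w(|x_i-x_j|),\qquad V_i:=\sum_{j\neq i}w_{ij},\qquad U(X):=\sum_{i<j}w_{ij}-m|X| ,
\end{align}
so that $\cK=-\Delta+\lambda U-E_0$ on each $N$-particle sector.

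Given $R,\kappa>0$, we say that $X$ \emph{can be improved at} $y\in\Omega$ if there is a configuration $X'$ which agrees with $X$ outside $B(y,R)$ and satisfies
\begin{align}\label{eq:improve}
|X'|\leq|X|+1,\qquad U(X')<U(X)-\kappa .
\end{align}
This property depends only on the particles in $B(y,R+2)$. We always assume that $L\geq L_0:=4(R+6)$, so that balls of radius $R+6$ are Euclidean.

\begin{thm}\label{thm:classical}
There are $R,\kappa>0$ and $s\in(0,\frac12)$, depending only on $d$ and $n$, such that for every $w$ satisfying Assumption~\ref{ass} there is a $g=g(d,n,w)\in(0,1)$ with the following property. If $X$ cannot be improved at $y$, then every particle in $B(y,2)$ belongs to a set of exactly $n$ particles, which has diameter at most $1$ and distance greater than $1+g$ to all other particles.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
We take $y=0$, and we will have $\kappa\leq\frac18$ and $s<\frac12$. Let $x_i\in B(0,R)$. Deleting this particle changes $U$ by $m-V_i$, and adding a second particle at the same point changes $U$ by $V_i+1-m$. Both changes are at least $-\kappa$, so
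\begin{align}\label{eq:Vi}
|V_i-(n-1)|\leq\tfrac78 .
\end{align}
Since $w\geq\frac12$ on $[0,1]$, a subset of $B(0,R)$ of diameter at most $1$ then contains at most $2n$ particles. Hence there is a $\nu=\nu(d,n)\geq1$ such that
\begin{align}\label{eq:density}
\text{a ball of radius $r\geq1$ contained in $B(0,R)$ has at most $\nu r^d$ particles.}
\end{align}

We can now fix the constants. Let
\begin{align}
\theta:=\frac{1}{32\cdot2^d\nu},\qquad\delta:=\frac{\theta}{2d+4},\qquad\kappa:=\frac\delta4 .
\end{align}
Choose an integer $k_0$ so large that
\begin{align}\label{eq:k0}
\Big(\frac\delta2\Big)^{d+1}\binom{k_0}{d+1}>2^d\nu^2(8+2k_0)^d ,
\end{align}
and put
\begin{align}\label{eq:Rs}
R:=11+2k_0,\qquad s:=\frac{\delta}{4\nu^2R^{2d}} .
\end{align}
Given $w$, choose $0<g_0<g_1<\dots<g_{2d+2}<1$ with $w(1+g_l)=\theta-l\delta$, and let $g:=g_0$. By \eqref{eq:slow} we have $w(1+g_l)-w(1+2^pg_l)\leq ps$ for every $p\in\mathbb N$. For $p=\lceil\log_2(2R)\rceil$ this is less than $\delta$, and therefore
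\begin{align}\label{eq:scales}
g_{l+1}\geq2Rg_l .
\end{align}

The main step is to exclude pairs at a distance where the potential is intermediate.

\begin{lem}\label{lem:edge}
No two particles in $B(0,8)$ have their distance in $(1,1+g]$.
\end{lem}

\begin{proof}
For $0\leq j\leq d+1$, let $P_j(r)$ be the number of pairs of particles in $B(0,r)$ whose distance lies in $(1,1+g_{2j}]$. Let $j\leq d$ and $r\leq R-3$, and put $t:=g_{2j+1}$. We replace each $x_i\in B(0,r)$ by $(1+t)x_i$ and leave the other particles in place. By \eqref{eq:scales}, no particle moves by more than $\frac12g_{2j+2}<\frac12$. In particular, nothing changes outside $B(0,R)$.

Distances between moved particles are multiplied by $1+t$, so their interactions do not increase. For each pair counted by $P_j(r)$, the interaction decreases by at least $w(1+g_{2j})-w(1+t)=\delta$.

Next consider a pair with exactly one member in $B(0,r)$, and write its original distance as $1+h$. It can only interact after the move if both members are in $B(0,R)$, and by \eqref{eq:density} there are at most $\nu^2R^{2d}$ such pairs. There are three cases.
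\begin{itemize}
\item If $h\leq0$, the interaction increases by at most $1-w(1)\leq s$.
\item If $h>g_{2j+2}$, the new distance is at least $1+h/2$, so the increase is at most $s$ by \eqref{eq:slow}.
\item If $0<h\leq g_{2j+2}$, the increase is at most $1$, and the pair is counted by $P_{j+1}(r+2)$ but not by $P_{j+1}(r)$.
\end{itemize}
Since $X$ cannot be improved, we conclude that
\begin{align}
\delta P_j(r)\leq P_{j+1}(r+2)-P_{j+1}(r)+s\nu^2R^{2d}+\kappa .
\end{align}
The last two terms add up to $\delta/2$. If $P_j(r)\geq1$, this gives
\begin{align}\label{eq:growth}
P_{j+1}(r+2)\geq P_{j+1}(r)+\tfrac\delta2P_j(r),
\end{align}
and \eqref{eq:growth} is trivial if $P_j(r)=0$.

Suppose that $P_0(8)\geq1$. Then $P_0(r)\geq1$ for all $r\geq8$, and induction on $k$ in \eqref{eq:growth} yields
\begin{align}
P_j(8+2k)\geq\Big(\frac\delta2\Big)^j\binom kj,\qquad 0\leq j\leq d+1,\quad0\leq k\leq k_0 .
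\end{align}
On the other hand, $P_{d+1}(8+2k_0)\leq\nu(8+2k_0)^d\cdot2^d\nu$ by \eqref{eq:density}. This contradicts \eqref{eq:k0}.
\end{proof}

Call two particles \emph{neighbors} if their distance is at most $1$. By Lemma~\ref{lem:edge}, two particles in $B(0,8)$ either are neighbors, in which case $w_{ij}\geq1-s\geq1-\theta$, or have distance greater than $1+g$, in which case $w_{ij}\leq\theta$. For $x_i\in B(0,6)$, the number of neighbors of $x_i$ therefore differs from $V_i$ by at most $2^d\nu\theta=\frac1{32}$. By \eqref{eq:Vi}, such a particle has exactly $n-1$ neighbors, and $|V_i-(n-1)|\leq\frac1{32}$.

The last step is a variant of Zykov's symmetrization from graph theory \cite{Z}. Let $x_j\in B(0,2)$, and suppose that two of its neighbors $x_i,x_k$ are not neighbors of each other. Delete $x_j$, and add one particle at $x_i$ and one at $x_k$. This changes $U$ by
\begin{align}
V_i+V_k-V_j-m+(1-w_{ij})+(1-w_{jk})+w_{ik}\leq n-1-m+\tfrac3{32}+3\theta\leq-\tfrac1{16}.
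\end{align}
As $\kappa<\frac1{16}$, this is impossible. So $x_j$ and its neighbors form a set of $n$ particles of diameter at most $1$. Each of them has all its $n-1$ neighbors within this set. By Lemma~\ref{lem:edge}, all other particles are at distance greater than $1+g$. This proves Theorem~\ref{thm:classical}.
\end{proof}

\section{Localization of the energy}\label{sec:loc}

In the rest of the paper $R,\kappa,s,w,g$ are as in Theorem~\ref{thm:classical}, and $\lambda\geq1$. The constants $c,C>0$ may change from line to line. They depend on $d,n,w$, but never on $\lambda$, $m$, $L$ or the particle number.

We partition $\Omega$ into congruent half-open cubes $z$, called \emph{cells}, with diameter between $\frac12$ and $1$. Let $y_z$ be the center of $z$ and $N_z$ the number of particles in $z$. Let $b_z(X)=1$ if $X$ can be improved at $y_z$, and $b_z(X)=0$ otherwise. This is a Borel function, because \eqref{eq:improve} is an open condition once it is specified which particles lie in $B(y_z,R)$.

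We will prove the following bounds. Notice that $\cK$ contains the exact ground state energy $E_0$, which we cannot compute.

\begin{thm}\label{thm:loc}
There is a $C_1>0$ such that for every set $A$ of cells, as quadratic forms,
\begin{align}
\sum_{z\in A}N_z^2&\leq C_1\big(\lambda^{-1}\cK+|A|\big),\label{eq:number}\\
\sum_{z\in A}b_z&\leq C_1\big(\lambda^{-1}\cK+\lambda^{-1/3}|A|\big).\label{eq:bad}
\end{align}
Here $|A|$ is the number of cells in $A$.
\end{thm}

\begin{proof}
Without any symmetry constraint, the ground state of $-\Delta+\lambda U$ on $L^2(\Omega^N)$ is unique and positive, hence symmetric. Therefore,
\begin{align}\label{eq:absolute}
-\Delta+\lambda U\geq E_0\qquad\text{on all of $L^2(\Omega^N)$, for every $N\geq0$.}
\end{align}
We will test \eqref{eq:absolute} on states in which the particles near $A$ have been removed or replaced.

Let $\alpha:\Omega\to[0,\frac\pi2]$ be Lipschitz and let $\Psi\in H^1(\Omega^N)$. For $S\subset\{1,\ldots,N\}$ define
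\begin{align}
\Psi_S:=\prod_{i\in S}\sin\alpha(x_i)\prod_{i\notin S}\cos\alpha(x_i)\,\Psi ,
\end{align}
and write $X=(X_S,X_{S^c})$. Then $\sum_S|\Psi_S|^2=|\Psi|^2$. We apply the IMS formula in each variable and discard the kinetic energy of the particles in $S$. This gives
\begin{align}\label{eq:IMS}
\Big\langle\Psi,\Big(\cK+\sum_i|\nabla\alpha(x_i)|^2\Big)\Psi\Big\rangle\geq\sum_S\int\Big(|\nabla_{S^c}\Psi_S|^2+\big(\lambda U(X)-E_0\big)|\Psi_S|^2\Big)\,dX .
\end{align}

To prove \eqref{eq:number}, we apply \eqref{eq:absolute} to $\Psi_S(X_S,\cdot)$ for each fixed $X_S$. With $p_i:=\sin^2\alpha(x_i)$, the right side of \eqref{eq:IMS} is then bounded below by
\begin{align}
&\lambda\sum_S\int\big(U(X)-U(X_{S^c})\big)|\Psi_S|^2\,dX\nonumber\\
&\qquad=\lambda\int\Big(\sum_{i<j}\big(1-(1-p_i)(1-p_j)\big)w_{ij}-m\sum_ip_i\Big)|\Psi|^2\,dX\nonumber\\
&\qquad\geq\lambda\int\sum_ip_i\big(\tfrac12V_i-m\big)|\Psi|^2\,dX .
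\end{align}
Take $\alpha(x)=e^{-\dist(x,A)}$, where $A\neq\emptyset$ is identified with the union of its cells. Then $|\nabla\alpha|^2\leq\alpha^2\leq2\sin^2\alpha$. Put $\pi_z:=e^{-2\dist(z,A)}$. For $x_i\in z$ we have $\pi_z/15\leq p_i\leq\pi_z$ and $V_i\geq\frac12(N_z-1)$. Hence
\begin{align}
\lambda^{-1}\cK\geq\sum_z\sum_{x_i\in z}p_i\big(\tfrac14N_z-n-2\big)\geq\sum_z\pi_z\big(cN_z^2-C\big).
\end{align}
Since $\pi_z=1$ for $z\in A$ and $\sum_z\pi_z\leq C|A|$, this proves \eqref{eq:number}.

We turn to \eqref{eq:bad}. Upon splitting $A$ into a bounded number of subsets, we may assume that the balls $B(y_z,R+6)$, $z\in A$, are disjoint. Let $M_z$ be one plus the number of particles in $B(y_z,R+6)$. This time we choose $\alpha=\frac\pi2$ on the balls $B(y_z,R+2)$ and $\alpha=0$ outside the balls $B(y_z,R+3)$, $z\in A$, with $|\nabla\alpha|\leq2$.

Fix $S$ and $X_S$. Wherever $\Psi_S\neq0$, all particles of $X_S$ lie in the balls $B(y_z,R+3)$, and no particle of $X_{S^c}$ lies in a ball $B(y_z,R+2)$. So $X_S$ alone determines $b_z(X)$ for $z\in A$, as well as the effect on $U$ of any change inside $B(y_z,R)$. Carrying out an improvement at each $z\in A$ with $b_z=1$ turns $X_S$ into a configuration $Y$, independent of $X_{S^c}$, such that
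\begin{align}\label{eq:gain}
U(Y,X_{S^c})\leq U(X)-\kappa\sum_{z\in A}b_z(X)\qquad\text{wherever }\Psi_S\neq0.
\end{align}
The configuration $(Y,X_{S^c})$ has at most $M_z$ particles in $B(y_z,R+6)$.

Let $\eta:=\frac12\lambda^{-1/3}$, and let $u$ be supported in $B(0,\eta)$ with $\|u\|_2=1$ and $\|\nabla u\|_2^2\leq C\eta^{-2}$. We apply \eqref{eq:absolute} to
\begin{align}
\Big(\bigotimes_{y\in Y}u(\cdot-y)\Big)\otimes\Psi_S(X_S,\cdot).
\end{align}
The new particles have kinetic energy at most $C\eta^{-2}\sum_zM_z$. Moving each point of $Y$ by less than $\eta$ only affects pairs contained in one of the balls $B(y_z,R+6)$, and so changes $U$ by at most $2\eta\|w'\|_\infty\sum_zM_z^2$. Together with \eqref{eq:gain} this gives
\begin{align}
\int\Big(|\nabla_{S^c}\Psi_S|^2+\big(\lambda U(X)-E_0\big)|\Psi_S|^2\Big)\,dX_{S^c}\geq\int\sum_{z\in A}\big(\lambda\kappa b_z-C\lambda^{2/3}M_z^2\big)|\Psi_S|^2\,dX_{S^c}.
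\end{align}
This inequality no longer involves $Y$, so no measurable choice of $Y$ is needed. We integrate over $X_S$, sum over $S$ and use \eqref{eq:IMS}, where $\sum_i|\nabla\alpha(x_i)|^2\leq4\sum_zM_z$. The result is
\begin{align}
\cK\geq\lambda\kappa\sum_{z\in A}b_z-C\lambda^{2/3}\sum_{z\in A}M_z^2 .
\end{align}
Finally, \eqref{eq:number} for the cells that meet the balls $B(y_z,R+6)$ shows that $\sum_{z\in A}M_z^2\leq C(\lambda^{-1}\cK+|A|)$. This proves \eqref{eq:bad}.
\end{proof}

\section{Decay in imaginary time}\label{sec:time}

The next theorem says that an operator which changes a local particle number by an amount not divisible by $n$ has small matrix elements between states of low energy. We allow such changes in many places at once, because the states in Theorem~\ref{thm:main} may lie far above $E_0$ in total energy. Let
\begin{align}
\tau:=\lambda^{-1/2}.
\end{align}

\begin{thm}\label{thm:charge}
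There is a $c_1>0$ such that the following holds for all sufficiently large $\lambda$. Let $\ell\geq1$, $r\geq40\ell^d$ and $T:=\lceil r\rceil\tau$, and let $B(y_1,r),\ldots,B(y_M,r)$ be disjoint balls. Let $O$ be a bounded operator on $\cF(L^2(\Omega))$. Suppose that, for each $i$, $O$ changes the number of particles in $B(y_i,\ell)$ by a fixed $k_i\notin n\mathbb Z$, and commutes with all bounded functions of the configuration in $B(y_i,r)\setminus B(y_i,\ell)$. Then
\begin{align}\label{eq:charge}
\big\|e^{-T\cK}Oe^{-T\cK}\big\|\leq\|O\|\,e^{-c_1\sqrt\lambda\,rM}.
\end{align}
\end{thm}

Theorem~\ref{thm:finite}(ii) is the case $M=1$. We first deduce the statements about the density matrix, and return to the proofs of Theorem~\ref{thm:finite}(iii) and Theorem~\ref{thm:charge} afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:finite}(i) using Theorem~\ref{thm:charge}]
Write $\gamma=\gamma_\Psi$, and let $\langle\cdot\rangle$ be the expectation in $\Psi$. With $\|\cdot\|_1$ the trace norm, define
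\begin{align}
D(x):=L^{-d}\sum_z\|\one_z\gamma\one_{z+x}\|_1 .
\end{align}
Since $\vartheta_x=\sum_z\one_{z+x}\vartheta_x\one_z$, we have $|\overline\gamma_\Psi(x)|\leq D(x)$. We will prove \eqref{eq:finite} for $D(x)$. By \eqref{eq:number}, the assumption $\cE\leq1$ and the Cauchy--Schwarz inequality,
\begin{align}\label{eq:apriori}
\sum_z\langle N_z^2\rangle\leq CL^d,\qquad\text{and}\qquad D(x)\leq L^{-d}\Tr\gamma\leq C\quad\text{for all }x.
\end{align}

Let $40\leq r\leq|x|-1$. By the polar decomposition there are operators $Q_z=\one_{z+x}Q_z\one_z$ with $\|Q_z\|\leq1$ and $\Tr(Q_z\gamma)=\|\one_z\gamma\one_{z+x}\|_1$. As $z$ and $z+x$ are disjoint, also $\|Q_z+Q_z^*\|\leq1$. The number $\cN_z$ of particles in $z\cup(z+x)$ commutes with $\dG(Q_z)$. For $t>0$ we set
\begin{align}
O_z:=t\,\dG(Q_z)\,\one_{\{2t\cN_z\leq1\}} .
\end{align}
Both $O_z$ and $O_z+O_z^*$ have norm at most $\frac12$. We use $\log(1+a)\geq a-a^2$ for $|a|\leq\frac12$ where $2t\cN_z\leq1$, and $t\cN_z\leq2t^2\cN_z^2$ elsewhere, to get
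\begin{align}\label{eq:log}
\log(1+O_z+O_z^*)\geq t\,\dG(Q_z+Q_z^*)-2t^2\cN_z^2 .
\end{align}

Each of the sets $B(y_z,r)\cup(z+x)$ meets at most $Cr^d$ of the others. We can thus divide the cells into at most $Cr^d$ classes, such that these sets are disjoint within each class. Let $A$ be one class. The operators $O_z$, $z\in A$, act in disjoint regions, so
\begin{align}
G:=\sum_{z\in A}\log(1+O_z+O_z^*)\qquad\text{satisfies}\qquad e^G=\prod_{z\in A}(1+O_z+O_z^*).
\end{align}
We expand the product. A term with $M$ non-trivial factors has norm at most $2^{-M}$. It satisfies the hypotheses of Theorem~\ref{thm:charge} with $\ell=1$ and $k_i=\pm1$, since the sets $z+x$, $z\in A$, lie outside all the balls. With $\epsilon:=e^{-c_1\sqrt\lambda r}$ we find
\begin{align}
\big\|e^{-T\cK}e^{G/2}\big\|^2=\big\|e^{-T\cK}e^Ge^{-T\cK}\big\|\leq(1+\epsilon)^{|A|}\leq e^{\epsilon|A|}.
\end{align}
In other words, $e^{-2T\cK}\leq e^{\epsilon|A|-G}$. The logarithm is operator monotone, and hence
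\begin{align}
G\leq\epsilon|A|+2T\cK .
\end{align}
We sum over the classes and take the expectation in $\Psi$. By \eqref{eq:apriori}, \eqref{eq:log} and $T\leq2r$,
\begin{align}
2tD(x)\leq C\big(\epsilon+r^{d+1}\cE+t^2\big).
\end{align}
The choice $t^2=\epsilon+r^{d+1}\cE$ gives
\begin{align}\label{eq:D}
D(x)\leq C\Big(e^{-c\sqrt\lambda\,r}+\sqrt{r^{d+1}\cE}\Big),\qquad40\leq r\leq|x|-1,
\end{align}
which implies \eqref{eq:finite}. If $\cE=0$, we take $r=|x|-1$ for $|x|\geq41$ and use \eqref{eq:apriori} for $|x|<41$. Then \eqref{eq:n0} shows that $\langle n_0\rangle\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statement about $I$ is proved in Appendix~\ref{app}. Given $\rho\in I$, we choose $\mu=e'(\rho)$. By \eqref{eq:lowenergy} and \eqref{eq:ensembles}, $\cE\to0$ as $L\to\infty$. So \eqref{eq:decay} follows from \eqref{eq:finite} with $r=|x|-1$.

To prove \eqref{eq:noBEC}, let $\gamma_{zz'}:=\|\one_z\gamma\one_{z'}\|$. Then $\gamma_{zz'}^2\leq\langle N_z\rangle\langle N_{z'}\rangle$, and \eqref{eq:apriori} gives $\sum_{z,z'}\gamma_{zz'}^4\leq CL^{2d}$. Next we sum $D(x)$ over the translations $x$ that map cells to cells. By \eqref{eq:apriori} and \eqref{eq:D}, for every $r\geq40$,
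\begin{align}
L^{-2d}\sum_{z,z'}\gamma_{zz'}\leq C\Big(r^dL^{-d}+e^{-c\sqrt\lambda\,r}+\sqrt{r^{d+1}\cE}\Big).
\end{align}
Letting first $L\to\infty$ and then $r\to\infty$, we see that the left side tends to zero. By H\"older's inequality,
\begin{align}
\|\gamma\|^2\leq\sum_{z,z'}\gamma_{zz'}^2\leq\Big(\sum_{z,z'}\gamma_{zz'}\Big)^{2/3}\Big(\sum_{z,z'}\gamma_{zz'}^4\Big)^{1/3}=o(L^{2d}).
\end{align}
Since $\rho>0$, this is \eqref{eq:noBEC}.
\end{proof}

We now prepare for the proof of Theorem~\ref{thm:charge}. It is a Peierls argument in space-time. Such arguments are standard for quantum lattice systems \cite{BKU,DFF}, and the use of a charge conserved modulo an integer resembles the analysis of error chains in \cite{DKLP}. Here Theorem~\ref{thm:loc} takes the place of a known reference configuration.

A \emph{cluster} of a configuration is a set of exactly $n$ particles with diameter at most $1+g/3$ and distance at least $1+2g/3$ to all other particles. Two clusters are either equal or disjoint. A particle that belongs to no cluster is called \emph{loose}. Whether a particle is loose depends only on the particles at distance less than $3$ from it. For $\Lambda\subset\Omega$ we define the \emph{charge}
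\begin{align}
q_\Lambda(X):=\#\{\text{loose particles of $X$ in $\Lambda$}\}\mod n .
\end{align}
Clearly $q_\Omega(X)=|X|$ modulo $n$.

Let $\mathcal L_z\subset\Omega^N$ be the set of configurations with a loose particle in the cell $z$, and put
\begin{align}
f_z(X):=\Big(1-\frac6g\,\inf_{X'\in\mathcal L_z}\max_i|x_i-x_i'|\Big)_+ ,
\end{align}
with $f_z=0$ if $\mathcal L_z$ is empty. This is a symmetric Lipschitz function with $|\nabla f_z|\leq6/g$, where $\nabla$ is the gradient in all $dN$ variables. If $b_z(X)=0$, the sets provided by Theorem~\ref{thm:classical} remain clusters when all particles are moved by less than $g/6$. Therefore,
\begin{align}\label{eq:f}
\one_{\mathcal L_z}\leq f_z\leq b_z .
\end{align}
Furthermore, $\nabla_if_z=0$ when $|x_i-y_z|>4$. So each particle affects only a bounded number of the $f_z$, and there is a $C_2>0$ such that for all real numbers $\xi_z$,
\begin{align}\label{eq:grad}
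\Big|\nabla\sum_z\xi_zf_z\Big|^2\leq C_2\sum_z\xi_z^2 .
\end{align}

Let $J\geq1$ be an integer and $T=J\tau$, and consider a continuous path $(X_t)_{0\leq t\leq T}$ in $\Omega^N$. A \emph{block} is a pair $(z,j)$, where $z$ is a cell and $0\leq j<J$. It is \emph{bad} if $f_z(X_t)=1$ for some $t\in[j\tau,(j+1)\tau]$. In particular, it is bad if $z$ contains a loose particle at such a time. Two blocks $(z,j)$ and $(z',j')$ are \emph{adjacent} if $|j-j'|\leq1$ and $\dist(z,z')\leq3$. Each block is adjacent to a bounded number of others. For a set $\cC$ of blocks, $\partial\cC$ denotes the set of blocks outside $\cC$ that are adjacent to a block of $\cC$.

\begin{lem}[Conservation of charge]\label{lem:conserve}
Let $\cC$ be a set of blocks such that no block of $\partial\cC$ is bad, and let $\Lambda_j$ be the union of the cells $z$ with $(z,j)\in\cC$. Then
\begin{align}
q_{\Lambda_0}(X_0)=q_{\Lambda_{J-1}}(X_T).
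\end{align}
\end{lem}

\begin{proof}
If a cell $z$ contains a loose particle at time $j\tau$, where $0<j<J$, then the adjacent blocks $(z,j-1)$ and $(z,j)$ are both bad. So either both or neither belong to $\cC$, and $q_{\Lambda_{j-1}}(X_{j\tau})=q_{\Lambda_j}(X_{j\tau})$. It remains to show that, for $\Lambda=\Lambda_j$, the function $t\mapsto q_\Lambda(X_t)$ is locally constant on $[j\tau,(j+1)\tau]$. By assumption, throughout this time interval,
\begin{align}\label{eq:collar}
\text{every loose particle within distance $3$ of $\Lambda$ lies in $\Lambda$.}
\end{align}

Fix $t_0$ in the interval. Let $S$ be the set of labels of the particles within distance $1$ of $\Lambda$ at time $t_0$, together with all members of their clusters at that time. For $t$ near $t_0$, the particles in $S$ are within distance $3$ of $\Lambda$, and the other particles are outside $\Lambda$. By \eqref{eq:collar}, the loose particles in $\Lambda$ at time $t$ are therefore exactly the loose particles in $S$.

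We claim that $|x_i-x_k|\geq1+2g/3$ at time $t_0$ whenever $i\in S$ and $k\notin S$. Suppose not. If one of the two particles belongs to a cluster, then the other belongs to the same cluster, which contradicts the definition of $S$. If both are loose, then both lie in $\Lambda$ by \eqref{eq:collar}, which contradicts $k\notin S$. This proves the claim.

For $t$ near $t_0$ all these distances still exceed $1+g/3$. So every cluster at time $t$ is contained in $S$ or disjoint from $S$. It follows that $q_\Lambda(X_t)=|S|$ modulo $n$ for all $t$ near $t_0$.
\end{proof}

Let $\mathbb E_X$ be the expectation for Brownian motion on $\Omega^N$ with generator $\Delta$, started at $X$. For an event $\mathsf A$ that is invariant under relabeling of the particles, we define an operator on Fock space by
\begin{align}
\big(\cS(\mathsf A)\Phi\big)(X):=\mathbb E_X\Big[\one_{\mathsf A}\,e^{-\int_0^T(\lambda U(X_t)-E_0)\,dt}\,\Phi(X_T)\Big].
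\end{align}
By the Feynman--Kac formula, this equals $e^{-T\cK}$ when $\mathsf A$ is the set of all paths. The kernel of $\cS(\mathsf A)$ is non-negative, so $\|\cS(\mathsf A)\|$ is increasing and countably subadditive in $\mathsf A$.

\begin{lem}[Peierls estimate]\label{lem:Peierls}
There is a $c_2>0$ such that for all sufficiently large $\lambda$, all $J$ and every set $\cB$ of blocks,
\begin{align}
\big\|\cS(\text{all blocks in $\cB$ are bad})\big\|\leq e^{-c_2\sqrt\lambda\,|\cB|}.
\end{align}
\end{lem}

The proof of Lemma~\ref{lem:Peierls} is given at the end of the section.

\begin{proof}[Proof of Theorem~\ref{thm:finite}(iii)]
Let $N\notin n\mathbb Z$. Given a path in $\Omega^N$, let $\cC$ be the union of those connected components of the set of bad blocks that contain a block with $j=0$. All loose particles of $X_0$ lie in $\Lambda_0$, so $q_{\Lambda_0}(X_0)=N\neq0$ modulo $n$. By Lemma~\ref{lem:conserve}, $\Lambda_{J-1}$ is not empty. Every path thus has a chain of $J$ distinct, successively adjacent bad blocks starting at $j=0$. There are at most $L^dC^J$ possible chains. By Lemma~\ref{lem:Peierls},
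\begin{align}
e^{-J\tau(E(N,L)-\mu N-E_0)}\leq L^d\big(Ce^{-c_2\sqrt\lambda}\big)^J .
\end{align}
Letting $J\to\infty$ gives $E(N,L)-\mu N-E_0\geq\frac12c_2\lambda$ for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charge}]
Let $J=\lceil r\rceil$. We use a path $X^+$ for the factor $e^{-T\cK}$ to the right of $O$, and a path $X^-$ for the adjoint of the factor to the left. To treat them together, we let the blocks $(z,j)$ range over $-J\leq j<J$, with the same notion of adjacency. For $j\geq0$, the block $(z,j)$ is bad if it is bad for $X^+$. For $j<0$, it is bad if $(z,-1-j)$ is bad for $X^-$.

Let $\cD_i$ be the connected set of blocks $(z,j)$ such that $j\in\{-1,0\}$ and $z$ meets $B(y_i,\ell+3)$, and let $\cD:=\bigcup_i\cD_i$. To a pair of paths we associate the union $\cC$ of those components of $\cD\cup\{\text{bad blocks}\}$ that meet $\cD$. This set is \emph{admissible}, by which we mean that it contains $\cD$ and that all its components meet $\cD$.

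A given admissible set $\cC$ occurs exactly when all blocks of $\cC\setminus\cD$ are bad and no block of $\partial\cC$ is bad. This is a condition $\mathsf A^-_\cC$ on $X^-$ together with a condition $\mathsf A^+_\cC$ on $X^+$. The finitely many products $\mathsf A_\cC^-\times\mathsf A_\cC^+$ partition the set of pairs of paths, so
\begin{align}\label{eq:expansion}
e^{-T\cK}Oe^{-T\cK}=\sum_{\cC\text{ admissible}}\cS(\mathsf A^-_\cC)^*\,O\,\cS(\mathsf A^+_\cC).
\end{align}
By Lemma~\ref{lem:Peierls}, the term belonging to $\cC$ has norm at most $\|O\|e^{-c_2\sqrt\lambda|\cC\setminus\cD|}$.

We next show that the terms with small $\cC$ vanish. Fix $i$, and let $\cC_i$ be the component of $\cC$ that contains $\cD_i$. Call $(z,j)$ an \emph{exit} for $i$ if $j\in\{-J,J-1\}$ or $z\not\subset B(y_i,r-3)$. Suppose that $\cC_i$ contains no exit. Let $\Lambda_j$ be the union of the cells $z$ with $(z,j)\in\cC_i$, and put $\Lambda:=\Lambda_{-1}\cup\Lambda_0$. Then
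\begin{align}\label{eq:Lambda}
B(y_i,\ell+3)\subset\Lambda\subset B(y_i,r-3),\qquad\Lambda_{-J}=\Lambda_{J-1}=\emptyset .
\end{align}
Let $X^+\in\mathsf A_\cC^+$. Since $\partial\cC_i\subset\partial\cC$, no block of $\partial\cC_i$ with $j\geq0$ is bad. If $X_0^+$ has a loose particle in a cell $z\subset\Lambda_{-1}$, then $(z,0)$ is bad and adjacent to $(z,-1)\in\cC_i$, so $z\subset\Lambda_0$. Together with Lemma~\ref{lem:conserve}, this gives
\begin{align}
q_\Lambda(X_0^+)=q_{\Lambda_0}(X_0^+)=q_{\Lambda_{J-1}}(X_T^+)=0 .
\end{align}
The same argument applies to $X^-$. Hence the ranges of both $\cS(\mathsf A_\cC^+)$ and $\cS(\mathsf A_\cC^-)$ consist of functions that vanish outside $\{q_\Lambda=0\}$.

Let $N^{(i)}$ be the number of particles in $B(y_i,\ell)$. Modulo $n$ we have
\begin{align}
q_\Lambda(X)-N^{(i)}=\big(|X|-N^{(i)}\big)-q_{\Omega\setminus\Lambda}(X).
\end{align}
By \eqref{eq:Lambda}, the left side depends only on the particles in $B(y_i,r)$, while the right side does not depend on the particles in $B(y_i,\ell)$. So $q_\Lambda-N^{(i)}$ is a function of the configuration in $B(y_i,r)\setminus B(y_i,\ell)$, and $O$ preserves its value. Consequently, $O$ maps functions vanishing outside $\{q_\Lambda=0\}$ to functions vanishing outside $\{q_\Lambda=k_i\}$. As $k_i\notin n\mathbb Z$, the term belonging to $\cC$ in \eqref{eq:expansion} is zero.

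In each remaining term, every $\cC_i$ contains an exit for $i$. Take a shortest chain in $\cC_i$ from $\cD_i$ to an exit. In one step, $j$ changes by at most $1$ and $\sup_{x\in z}|x-y_i|$ by at most $4$. The latter quantity is at most $\ell+4$ on $\cD_i$. Apart from its endpoints, the chain therefore has at least
\begin{align}
\min\Big\{J-2,\ \frac{r-\ell-7}4-1\Big\}\geq\frac r8
\end{align}
blocks. Their cells lie in $B(y_i,r)$ and they do not belong to $\cD_i$. Since the balls are disjoint, these blocks do not belong to $\cD$, and they are different for different $i$. Thus $p:=|\cC\setminus\cD|\geq rM/8$. In particular, $|\cD|\leq C\ell^dM\leq Cp$.

An admissible set can be reconstructed by exploring outwards from $\cD$ in a fixed order, and recording for each adjacent block whether it belongs to $\cC$. This takes at most $C|\cC|$ binary choices. So there are at most $C^p$ admissible sets with $|\cC\setminus\cD|=p\geq rM/8$, and
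\begin{align}
\big\|e^{-T\cK}Oe^{-T\cK}\big\|\leq\|O\|\sum_{p\geq rM/8}\big(Ce^{-c_2\sqrt\lambda}\big)^p .
\end{align}
For large $\lambda$ this gives \eqref{eq:charge} with $c_1=c_2/16$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Peierls}]
In a bad block, $f_z$ is either large for a long time or changes quickly. To make this precise, let $a_k:=2^{-k/4}/32$, so that $\sum_{k\geq0}a_k<\frac14$. If $(z,j)$ is bad, then one of the following alternatives holds.
\begin{enumerate}
\item[(a)] $\int_{j\tau}^{(j+1)\tau}f_z(X_t)\,dt\geq\tau/2$.
\item[(b)] For some $k\geq0$, some dyadic subinterval $[t,t']$ of $[j\tau,(j+1)\tau]$ of length $2^{-k}\tau$, and some sign $\sigma$, we have $\sigma\big(f_z(X_{t'})-f_z(X_t)\big)\geq a_k$.
\end{enumerate}
Indeed, if (b) fails, then $|f_z(X_t)-f_z(X_{j\tau})|\leq\sum_ka_k$ at all dyadic times $t$, and by continuity on the whole interval. Since $f_z$ reaches the value $1$, it then stays above $\frac12$.

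Fix, for each block of $\cB$, either (a), or (b) with a specific subinterval and sign. Let $\mathsf A$ be the event that all the chosen conditions hold. Then $\one_{\mathsf A}$ is bounded by the product over the blocks of the factors
\begin{align}
&\exp\Big(\frac\lambda{C_1}\int_{j\tau}^{(j+1)\tau}f_z(X_t)\,dt-\frac{\lambda\tau}{2C_1}\Big)&&\text{in case (a),}\label{eq:wa}\\
&\exp\Big(\sigma\xi_k\big(f_z(X_{t'})-f_z(X_t)\big)-\xi_ka_k\Big),\qquad\xi_k:=\frac{2^ka_k}{2C_2\tau},&&\text{in case (b).}\label{eq:wb}
\end{align}

We insert this product in place of $\one_{\mathsf A}$, and divide $[0,T]$ into intervals of a length $h$ that refines all the chosen dyadic intervals. By the Markov property, the resulting operator is the product of the constant factors in \eqref{eq:wa} and \eqref{eq:wb} and of one operator
\begin{align}
e^{-F}e^{-h(\cK-W)}e^F,\qquad W=\frac\lambda{C_1}\sum_{z\in A}f_z,\qquad F=\sum_{z\in A'}\sigma_z\xi_{k_z}f_z,
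\end{align}
for each short interval. Here $A$ consists of the cells of the blocks of type (a) whose time interval contains the short interval. Similarly, $A'$ consists of the cells of the blocks of type (b) whose chosen subinterval contains it.

We estimate these operators by Davies' method \cite{D}. Let $\Phi_t:=e^{-F}e^{-t(\cK-W)}e^F\Phi$, with $\Phi$ in the $N$-particle sector. As $F$ is bounded, symmetric and Lipschitz, we have for $t>0$,
\begin{align}
\frac{d}{dt}\|\Phi_t\|^2=-2\big\langle\Phi_t,\big(\cK-W-|\nabla F|^2\big)\Phi_t\big\rangle .
\end{align}
By \eqref{eq:bad} and \eqref{eq:f}, $\cK-W\geq-\lambda^{2/3}|A|$. Using also \eqref{eq:grad}, we get, uniformly in $N$,
\begin{align}
\big\|e^{-F}e^{-h(\cK-W)}e^F\big\|\leq\exp\Big(h\lambda^{2/3}|A|+hC_2\sum_{z\in A'}\xi_{k_z}^2\Big).
\end{align}
We multiply these bounds and recall that $\tau=\lambda^{-1/2}$. It follows that $\|\cS(\mathsf A)\|$ is at most a product with one factor for each block of $\cB$, namely
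\begin{align}
&\exp\Big(\lambda^{1/6}-\frac{\sqrt\lambda}{2C_1}\Big)&&\text{in case (a),}\\
&\exp\big(2^{-k}\tau C_2\xi_k^2-\xi_ka_k\big)=\exp\Big(-\frac{2^{k/2}\sqrt\lambda}{4096\,C_2}\Big)&&\text{in case (b).}
\end{align}
Finally, we sum over the choices made for each block. The norm in the lemma is then at most
\begin{align}
\bigg[\exp\Big(\lambda^{1/6}-\frac{\sqrt\lambda}{2C_1}\Big)+\sum_{k\geq0}2^{k+1}\exp\Big(-\frac{2^{k/2}\sqrt\lambda}{4096\,C_2}\Big)\bigg]^{|\cB|}.
\end{align}
For a suitable $c_2>0$ and all large $\lambda$, the bracket is at most $e^{-c_2\sqrt\lambda}$.
\end{proof}

\appendix
\section{Facts about the energy density}\label{app}

It is standard that, for a bounded, non-negative potential of finite range, the limit $e(\rho)$ exists, does not depend on the boundary conditions, and is convex on $[0,\infty)$; see \cite{Ru,Ro}. We collect the further facts used above. In this appendix, constants may also depend on $\lambda$ and $\rho$.

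Since $w\geq\frac12$ on $[0,1]$, we have
\begin{align}\label{eq:superstable}
\sum_{i<j}w_{ij}\geq\frac14\sum_zN_z(N_z-1)\geq c\frac{N^2}{L^d}-\frac N4 .
\end{align}
In particular, the minimum in \eqref{eq:K} is attained, and the minimizers satisfy $N\leq CL^d$. Using also the constant trial function, we get
\begin{align}\label{eq:ebounds}
\lambda\big(c\rho^2-\tfrac14\rho\big)_+\leq e(\rho)\leq\tfrac12\rho^2\int v .
\end{align}

To see that $e$ is differentiable at $\rho>0$, let $N/L^d\to\rho$ and dilate the ground state $\Psi$ of $H(N,L)$ by a factor $t\in[\frac12,2]$. This gives
\begin{align}
E(N,tL)\leq\varphi_L(t):=t^{-2}\|\nabla\Psi\|^2+\lambda\Big\langle\Psi,\sum_{i<j}w(t|x_i-x_j|)\Psi\Big\rangle,
\end{align}
with equality at $t=1$. Only pairs at distance at most $4$ contribute. Their number is at most $C\sum_zN_z^2$, which has expectation at most $CL^d$ by \eqref{eq:superstable}. As $w\in C^2$, it follows that $|\varphi_L'|+|\varphi_L''|\leq CL^d$. If $b$ is a limit point of $L^{-d}\varphi_L'(1)$, we obtain
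\begin{align}
t^de(\rho t^{-d})\leq e(\rho)+b(t-1)+C(t-1)^2 .
\end{align}
So the convex function $e$ is touched from above at $\rho$ by a smooth function, and is therefore differentiable there. By convexity, $e'$ is continuous and non-decreasing on $(0,\infty)$. By \eqref{eq:ebounds}, it tends to $0$ as $\rho\to0$ and to $\infty$ as $\rho\to\infty$. Hence the set $I$ in \eqref{eq:I} is a compact interval of positive length.

Finally, let $\mu=e'(\rho)$. The minimizers in \eqref{eq:K} have bounded density, so every limit point of $L^{-d}E_0$ has the form $e(\rho')-\mu\rho'$ with $\rho'\geq0$. By convexity this is at least $e(\rho)-\mu\rho$. The opposite inequality is immediate from the definition of $E_0$, and so
\begin{align}\label{eq:ensembles}
\lim_{L\to\infty}L^{-d}E_0=e(\rho)-\mu\rho .
\end{align}

\end{document}
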